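\documentclass{amsart}

\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[$BP$ is not a Thom spectrum at $2$]{The $2$-primary Brown--Peterson
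spectrum is not a Thom spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no Thom spectrum has the mod $2$ cohomology of the
Brown--Peterson spectrum $BP$. The base space is arbitrary, and no
multiplicative structure is assumed. The obstruction already occurs in a
finite range of degrees, so Ravenel's spectra $T(n)$ are not Thom
spectra at $2$ when $n$ is large. The proof rests on two rigidity theorems.
The first uses $2$-adic measures to show that the Chern classes generating
the cohomology of a space are, in each parity, either all indecomposable or
indecomposable only in an extremely sparse set of degrees. The second
identifies the cohomology of a hypothetical base space, up to filtration,
with an algebra built from Steinberg representations. Lannes' theory then
reduces the problem to a system of equations on the Fano plane, which has a
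nonzero solution in characteristic $2$ and none in characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sph$ denote the $2$-complete sphere spectrum. In \cite{ABGHR}, Ando,
Blumberg, Gepner, Hopkins and Rezk regard a map
\[
f\colon X\longrightarrow BGL_1\Sph
\]
as a local system of free rank one modules, and its Thom spectrum $Mf$ as
the colimit. Over a connected space $X=BG$ this is the homotopy quotient
$\Sph/G$. They go on to characterize the functor $f\mapsto Mf$. Such a
characterization does not say which spectra occur as values of the functor,
and that older question has proved to be delicate.

Some spectra with no evident connection to bordism do occur. Mahowald showed
that $H\F_2$ is a Thom spectrum over $\Omega^2S^3$ \cite{Mah79,Priddy}.
Others do not. For $ko$ and $ku$ this is due to Mahowald and Rudyak
\cite{Mah87,Rudyak}; see also \cite{AHL}. For $tmf$ and for truncated
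Brown--Peterson spectra there are results assuming that $f$ is a loop map or
a double loop map \cite{Chatham,AKC}.

The Brown--Peterson spectrum \cite{BrP} is the basic test case. It is a
summand of the Thom spectrum $MU_{(2)}$, and after halving degrees its
cohomology is that of $H\F_2$. Primary operations therefore give no
obstruction: doubling $H^*(\Omega^2S^3)$ produces an unstable algebra with
exactly the required Thom module. Priddy showed in the 1970s that $BP$ is not
the Thom spectrum of a double loop map. His argument is recorded in
\cite{Lewis} and \cite[\S2]{Dev}; see also \cite{Richter}. It uses
Dyer--Lashof operations, and so does not apply to a general base space.

In this paper we settle the general question at the prime $2$.

\begin{Theorem}[\S\ref{sec:fano}, \S\ref{sec:finite}]\label{thm:main}
There is no space $X$ and map $f\colon X\to BGL_1\Sph$ such that
$H^*(Mf;\F_2)\cong H^*(BP;\F_2)$ as modules over the Steenrod algebra.
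In fact, there is an integer $n_0$ such that no such isomorphism exists in
degrees at most $n_0$.
\end{Theorem}

Base change to $\Sph$ does not affect mod $2$ cohomology, so the theorem
covers vector bundles and integral or $2$-local spherical fibrations as well.
Thus no stable tangential structure has $BP$ as its $2$-local bordism theory,
and no action of a loop space on $\Sph$ has the completion of $BP$ as its
completed quotient. There are consequences for related spectra.

\begin{Corollary}[\S\ref{sec:finite}]\label{cor:main}
At the prime $2$, neither Pengelley's summand $BoP$ of $MSU$ nor, for large
$n$, Ravenel's spectrum $T(n)$ is a Thom spectrum.
\end{Corollary}

By contrast, $T(1)$ is a Thom spectrum over $\Omega S^3$.

The difficulty in proving Theorem~\ref{thm:main} is that the Thom
isomorphism determines only the Betti numbers of $X$. Neither the cup product
nor the Steenrod action is given. Most of our work goes into determining
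them.

We first show that $f$ can be replaced by a $2$-adic complex bundle $\xi$,
whose Chern classes then generate the cohomology of $X$. A relation among
these classes lifts to $K$-theory, where its linear part is a bounded measure
on $\Z_2$. The moments of such a measure cannot vanish often without
vanishing identically, and this gives a general dichotomy.

\begin{Theorem}[Theorem~\ref{thm:dichotomy}]
Suppose that $H^*(X;\Z_2)$ is torsion-free and generated by the Chern classes
of one virtual bundle. In each parity, either $c_m$ is rationally
indecomposable for every $m\ge2$, or the $m$ for which it is form finitely many
sequences, each term of which is exponentially large in the preceding term.
\end{Theorem}

Comparison with the Poincar\'e series of $BP$ then shows that every Chern
class of $\xi$ is indecomposable mod $2$. This excludes the double of
$H^*(\Omega^2S^3)$, and it leaves only one possibility for the associated
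graded algebra.

\begin{Theorem}[Theorem~\ref{thm:rigid}]
Let $Y$ be a quotient of the unstable algebra $H^*(BU;\F_2)$ whose Thom module
is $H^*(BP;\F_2)$, and in which every Chern class is indecomposable. Filter
$Y$ by powers of its augmentation ideal. Then $\gr Y$ is the quadratic algebra
whose $k$th piece is the Steinberg summand of $\F_2[x_1,\dots,x_k]$.
\end{Theorem}

Finally, let $V=(\Z/2)^3$. Lannes' theory shows that $\Map(BV,X^\wedge_2)$ has
torsion-free cohomology. It carries a class $y_a$ of degree $2$ for each
character $a$ of $V$, and each line $\{a,a',a''\}$ of the Fano plane
$V^\vee\setminus 0$ gives an integral relation
\[
y_ay_{a'}+y_{a'}y_{a''}+y_{a''}y_a=0.
\]
Mod $2$, the products indexed by bases of $V^\vee$ span the Steinberg
representation of $GL_3(\F_2)$. In characteristic zero the seven relations
force these products to vanish. This is the contradiction.

Several of our tools come from elsewhere. Logarithms and $p$-adic measures
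are used to study orientations in \cite{Rezk,AHR}. The relation between the
length filtration of the Steenrod algebra and Steinberg summands is due to
Mitchell and Priddy \cite{MP}, and the multiplicative structure on Steinberg
modules is studied in \cite{MNP}. The use of Lannes' functor to prove
non-realization theorems goes back to Kuhn and Schwartz
\cite{Kuhn,Schwartz98}, and its behavior on spaces with even cohomology is
treated in \cite{DL}. Commutative algebras with relations like those above
were attached to oriented matroids by Cordovil \cite{Cordovil}; the Fano
matroid is not orientable.

\begin{Remark}
We do not treat odd primes, and our last step is special to $2$. At an odd
prime the Teichm\"uller lift of the determinant is $-1$ on a transposition,
and twisting the Steinberg representation by it solves the analogous
equations in characteristic zero. We also do not obtain an explicit value of
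$n_0$.
\end{Remark}

\section{Chern classes and Thom spectra}

In this section we show that a base space for $BP$ would have cohomology
generated by Chern classes, all of them indecomposable. After fixing notation
in \S\ref{sec:modules}, we produce the Chern classes in \S\ref{sec:bundle}.
We prove the dichotomy in \S\ref{sec:measures} and apply it in
\S\ref{sec:growth}.

\subsection{Thom modules}\label{sec:modules}

Cohomology has coefficients in $\F_2$ unless others are displayed. The
\emph{weight} of a class of even degree is half its degree. Let $\cP$ be the
quotient of the Steenrod algebra by the two-sided ideal $(\Sq^1)$, and put
$P^i=\Sq^{2i}$. Graded by weight, $\cP$ is a copy of the Steenrod algebra. We
write $\chi$ for its antipode and $Q_n\in\cP$ for its Milnor primitive of
weight $2^{n+1}-1$. The cohomology of $BP$ is the free $\cP$-module on one
generator, and has Poincar\'e series
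\[
h(t)=\prod_{i\ge1}(1-t^{2^i-1})^{-1}.
\]

Let $R=H^*(BU)=\F_2[w_1,w_2,\dots]$, where $w_j$ is the reduction of $c_j$.
The usual Wu formulas hold for $P^iw_j$. Let $\fm$ be the augmentation ideal,
and $p_j$ the $j$th power sum of the Chern roots. In the Thom module
$RU=H^*(MU)$ we have
\[
P^jU=w_jU,\qquad Q_nU=p_{2^{n+1}-1}U .
\]
One must distinguish $\theta(z)U$ from $\theta(zU)$. If $\theta\in\cP$ has
coproduct $\sum\theta'\otimes\theta''$, then
\begin{equation}\label{eq:untwist}
z\cdot\theta U=\sum\theta'\bigl(\chi(\theta'')(z)\,U\bigr).
\end{equation}

The $p_j$ transform under $\cP$ like the powers $x^j$ of a class of weight
one. Modulo $\fm^2$, the $w_j$ transform like the $x^{j-1}$. Let $\alpha(n)$
be the number of ones in the binary expansion of $n$. We use two standard
facts. First, $\cP x^n$ lies in the span of the $x^m$ with
$\alpha(m)\le\alpha(n)$. Second, if $n$ is not of the form $2^s-1$, then
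moving a binary digit gives an $r$ with
\begin{equation}\label{eq:digit}
\alpha(n-2^r)=\alpha(n),\qquad P^{2^r}x^{n-2^r}=x^n.
\end{equation}
In particular $x^n\in\cP x^{2^{\alpha(n)}-1}$. By Newton's identities,
\[
\fo=(w_1,w_3,w_5,\dots)=(p_1,p_2,p_3,\dots),
\]
so this ideal is $\cP$-stable.

For an admissible sequence $I$, write $P^IU=f_IU$. If $i$ exceeds the weight
of $z$, then $P^i(zU)=\sum_{r<i}P^r(z)w_{i-r}U$. It follows that
$f_I\in\fm^k$ when $I$ has length $k$. We have $f_{(j)}=w_j$ and
\begin{equation}\label{eq:length2}
f_{(a,b)}\equiv\sum_i\binom{b-1}{i}w_{b+i}w_{a-i}\pmod{\fm^3}.
\end{equation}

\begin{Definition}
A \emph{free quotient} of $R$ is a quotient $Y=R/J$ by a $\cP$-stable
homogeneous ideal such that $\theta\mapsto\theta U$ is an isomorphism
$\cP\to YU$.
\end{Definition}

\begin{Lemma}\label{lem:w1}
Let $Y$ be a free quotient, or the cohomology of a space $X$ with
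$H^*(Mf)\cong H^*(BP)$, and define $w_j\in Y$ by $P^jU=w_jU$. Then:
\begin{enumerate}
\item $w_1^2=0$ and $(Y/w_1)U\cong\cP/\cP P^1$;
\item multiplication by $w_1$ is an isomorphism $Y/w_1\to w_1Y$;
\item $P^1$ is an exact differential on the part of $Y$ of weight at least $2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In weight $2$, $Y$ has basis $w_2$. Since $P^2P^1U=(w_1^3+w_1w_2)U$ is
nonzero, $w_1^2\ne w_2$, and so $w_1^2=0$. Operations of positive weight
therefore kill $w_1$, which gives $w_1\cdot\theta U=\theta P^1U$. The left
annihilator of $P^1$ is $\cP P^1$, so (1) and (2) follow. On $Y/w_1$ the
actions of $P^1$ with and without the Thom class agree. The $P^1$-homology of
$\cP/\cP P^1$ is $\F_2$ in weight zero. By (2), the $P^1$-homology of $Y$ is
then spanned by $1$ and $w_1$.
\end{proof}

\subsection{Reduction to a complex bundle}\label{sec:bundle}

Let $X$ be a connected space whose cohomology is even and of finite type.
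Then $H=H^*(X;\Z_2)$ is even, and finitely generated and free in each degree.
Write $H^m$ for its part of weight $m$. The Chern character embeds the
$2$-adic $K$-theory $K=K^0(X;\Z_2)$ in $\widehat H=\prod_m H^m\otimes\Q$, and
we write $z_m$ for the components of $z\in\widehat H$. The filtration
$F_m=K\cap\widehat H^{\ge m}$ is complete, with $F_m/F_{m+1}=H^m$. The
operation $\psi^k$ acts in weight $m$ by $k^m$. We use Adams' integrality
theorem \cite{Adams}, which also applies to Thom spectra over $X$:
\begin{equation}\label{eq:adams}
\text{if }z\in F_m,\text{ then }2^rz_{m+r}\text{ is integral and reduces to }
\chi(P^r)z_m.
\end{equation}
A class $\xi\in F_1$ is a map $X\to BU^\wedge_2$, and so has Chern classes in
$H$.

\begin{Proposition}\label{prop:bundle}
If $H^*(Mf)\cong H^*(BP)$, then there is a class $\xi\in F_1$ with
$P^jU=c_j(\xi)U$ for all $j$. Consequently $H^*(X)$ is a free quotient of $R$,
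and the $c_j(\xi)$ generate $H$.
\end{Proposition}

\begin{proof}
By the Thom isomorphism, $X$ is connected and $H^*(X)$ is even and of finite
type. Since $H^1(X)=0$, the orientation character $\pi_1X\to\Z_2^\times$ is
trivial. The Atiyah--Hirzebruch spectral sequence for $Mf$ collapses, so $Mf$
has a $K$-theory Thom class. Write its Chern character as $uU$. The element
$u\in1+\widehat H^{\ge1}$ is well defined modulo $1+F_1$, and
$\psi^k(u)/u\in1+F_1$ for $k\in\Z_2^\times$. The corresponding element for a
class $\xi\in F_1$ is
\[
u(\xi)=\exp\Bigl(\frac{\xi_1}2+\sum_{m\ge2\text{ even}}\frac{B_m}{m}\,\xi_m\Bigr).
\]
By \eqref{eq:adams}, $u$ determines the classes $\chi(P^r)U/U$, and these
determine the classes $P^jU/U$. It therefore suffices to find $\xi$ with
$u\equiv u(\xi)$ modulo $1+F_1$. Since $2u_1$ is integral, we may divide by a
suitable $u(\xi)$ and assume that $u_1=0$.

Put $\ell(z)=(1-\psi^2/2)\log z$. For $z\in1+F_2$ we have
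$z^2/\psi^2z\in1+2F_2$, so $\ell(z)=\frac12\log(z^2/\psi^2z)$ lies in $F_2$.
On the associated graded groups $\ell$ is multiplication by $1-2^{m-1}$, a
unit for $m\geq 2$. Hence $\ell$ gives isomorphisms $1+F_2\cong F_2$ and
$1+\widehat H^{\ge2}\cong\widehat H^{\ge2}$, commuting with Adams operations.
Set $\lambda=\ell(u)$. Then $(\psi^k-1)\lambda\in F_2$ for
$k\in\Z_2^\times$, and we are free to change $\lambda$ by elements of $F_2$.

Let $\iota=\psi^{-1}$. By \eqref{eq:adams}, the operator $1+\iota$ on $F_2/2$
raises filtration by one and induces $P^1$ on the associated graded group. By
Lemma~\ref{lem:w1} and completeness, its kernel equals its image. Thus the
Tate cohomology of $\iota$ on $F_2/2$ vanishes. Multiplication by $2$ is then
bijective on the Tate cohomology of $F_2$, so that vanishes too.

It follows that $(\iota-1)\lambda=(\iota-1)z$ for some $z\in F_2$.
Subtracting $z$, we may assume that $\lambda$ has only components of even
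weight. Then $(\psi^5-1)\lambda$ is invariant under $\iota$, so it equals
$(1+\iota)\eta$ for some $\eta\in F_2$. That is,
$\lambda_m=2\eta_m/(5^m-1)$ for even $m$.

By Iwasawa's construction of the $2$-adic zeta function
\cite[Theorem 7.10 and Lemma 7.12]{Wash}, there is a $g\in\Z_2[[T]]$ with
\[
g(5^m-1)=(1-2^{m-1})(5^m-1)\frac{B_m}{2m}\qquad(m\ge2\text{ even}).
\]
It is a unit, since $g(24)=-1$. The class $\xi=g(\psi^5-1)^{-1}\eta\in F_2$
satisfies $\ell(u(\xi))=\lambda$, as required.

The resulting map $RU\to H^*(Mf)$ is $\cP$-linear, and is onto because its
target is generated by $U$. The last assertion follows from Nakayama's lemma.
\end{proof}

\subsection{Relations and measures}\label{sec:measures}

\begin{Definition}
A set of positive integers is \emph{lacunary} if it is a finite union of sets
with the following property: for some $\epsilon>0$, any two elements $m<m'$
satisfy $m'\ge2^{\epsilon m}$.
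\end{Definition}

\begin{Lemma}\label{lem:lacunary}
Let $E$ be lacunary. Then $E$ has $O(\log\log y)$ elements below $y$, and
there are arbitrarily large $y$ with $\prod_{j\in E,\,j\le y^2}j\le y^{1/4}$.
\end{Lemma}

\begin{proof}
Write $E$ as a union of $r$ sets as in the definition. In each of them,
consecutive elements eventually satisfy $m'\ge m^2$. This gives the first
claim, and also a bound $\prod_{j\in E,\,j\le x}j\le Cx^{2r}$. Put
$\kappa=20r$. For large $x$, each of the $r$ sets has at most one element in
$(x,x^{\kappa^{r+1}}]$. So one of the intervals
$(x^{\kappa^i},x^{\kappa^{i+1}}]$ with $0\le i\le r$ misses $E$. Hence there
are arbitrarily large $x$ with $E\cap(x,x^{20r}]$ empty, and we take
$y=x^{10r}$.
\end{proof}

\begin{Theorem}\label{thm:dichotomy}
Let $X$ be a connected space with even cohomology of finite type, and suppose
that the Chern classes of some $\xi\in F_1$ generate $H$. Let $E$ be the set
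of $m$ such that $c_m(\xi)$ is indecomposable in $H\otimes\Q$. In each parity,
either $E$ contains every $m\ge2$ of that parity, or the elements of $E$ of
that parity form a lacunary set.
\end{Theorem}

\begin{proof}
Suppose that $m_0\ge2$ is not in $E$. Then there is an integral relation among
the Chern classes in weight $m_0$ whose linear term is nonzero. The map
\[
K^0(BU;\Z_2)=\Z_2[[\gamma_1,\gamma_2,\dots]]\longrightarrow K
\]
is onto on associated graded rings, so this relation is the leading term of an
element $\rho$ of its kernel. Let $\sum_{i\ge m_0}a_i\gamma_i$ be the linear
part of $\rho$; thus $a_{m_0}\ne0$. Let $\mu$ be the $\Z_2$-valued measure on
$\Z_2$ defined by
\[
\int(1+t)^z\,d\mu(z)=\sum_i(-1)^{i-1}a_i(1+t)t^{i-1}.
\]
In terms of Chern roots, $\ch\gamma_i$ is congruent modulo decomposables to
$\frac{(-1)^{i-1}}{i}\sum_j(e^{x_j}-1)^i$. Differentiating this power series,
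we find that the component of $\ch\rho$ in weight $m$ is congruent to
\[
\Bigl(\int z^{m-1}d\mu\Bigr)\frac1{m!}\sum_jx_j^m
\ \equiv\ \pm\Bigl(\int z^{m-1}d\mu\Bigr)\frac{c_m}{(m-1)!}.
\]
So the moment $\int z^{m-1}d\mu$ vanishes for every $m\in E$, and does not
vanish for $m=m_0$.

Consider $n\ge1$ with the parity of $m_0-1$. Writing a nonzero element of
$\Z_2$ as $\pm2^i5^s$, we obtain series $g_i\in\Z_2[[T]]$, independent of $n$,
such that
\[
\int z^nd\mu=\sum_{i\ge0}2^{in}g_i(5^n-1).
\]
They are not all zero; let $g$ be the first nonzero one. If the $n$th moment
vanishes, then $g(5^n-1)$ has $2$-adic valuation at least $n$.

By Weierstrass preparation, $g$ is the product of a power $2^\kappa$, a unit,
and a monic polynomial of some degree $d$. If $d=0$, only finitely many moments
of the given parity vanish. Otherwise, for each vanishing moment there is a root
$\beta$ such that $5^n-1-\beta$ has valuation at least $(n-\kappa)/d$. If
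$n<n'$ give the same root, then $5^{n'}-5^n$ has valuation at least
$(n-\kappa)/d$, and so
\[
n'-n\ge2^{(n-\kappa)/d-2}.
\]
Thus these $n$ form a lacunary set, as do the integers $n+1$.
\end{proof}

\subsection{Indecomposability}\label{sec:growth}

To apply Theorem~\ref{thm:dichotomy} we must exclude the possibility that all
even Chern classes are indecomposable while few odd ones are. The next lemma
provides the relations needed for this.

\begin{Lemma}\label{lem:squares}
Let $Y=R/J$ be a free quotient in which $w_{2k}$ is indecomposable for all
$k$. Then $w_j^2\in(w_1,\dots,w_{j-1})$ in $Y$, for every $j\ge1$.
\end{Lemma}

\begin{proof}
We show that $J$ contains an element congruent modulo $\fm^3$ to
\begin{equation}\label{eq:square}
w_j^2+\sum_{\alpha(a-1)<\alpha(j-1)}\lambda_a\,w_aw_{2j-a}.
\end{equation}
Every other monomial in such an element has a factor of weight less than $j$,
so this suffices.

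First let $j$ be a power of $2$. By \eqref{eq:length2}, the coefficient of
$w_j^2$ in $f_{(2j-b,b)}$ is $\binom{b-1}{j-b}$. This is even, because
$j-b>0$, and $b-1$ and $j-b$ have disjoint binary digits. So $w_j^2$ occurs in
no $f_I$. By freeness, $J$ contains the sum of $w_j^2$ and some $f_I$'s. Its
linear term vanishes by hypothesis, and $\alpha(a-1)<\alpha(j-1)$ for all
$a<j$. This gives \eqref{eq:square}.

For other $j$, apply \eqref{eq:digit} to $n=j-1$ and put $i=j-2^r$. Then
$P^{2^{r+1}}(w_i^2)=(P^{2^r}w_i)^2\equiv w_j^2$ modulo $\fm^3$. Since
operations do not increase $\alpha$, applying $P^{2^{r+1}}$ to the relation
for $i$ gives the relation for $j$.
\end{proof}

\begin{Proposition}\label{prop:indec}
In the situation of Proposition~\ref{prop:bundle}, every $w_j$ is
indecomposable in $Y=H^*(X)$.
\end{Proposition}

\begin{proof}
Write $E=E_{\mathrm{odd}}\sqcup E_{\mathrm{ev}}$. If $j\in E$, then $w_j$ is
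indecomposable. If $E_{\mathrm{odd}}$ contains all odd integers we are done,
because $P^1w_{2k}=w_{2k+1}+w_1w_{2k}$. As $1\in E$, we may assume that
$E_{\mathrm{odd}}$ is lacunary, and seek a contradiction.

The algebra $H\otimes\Q$ is generated by the $c_j$ with $j\in E$, and has
Poincar\'e series $h$. Its dimension in weights at most $n$ is at least
$(\sqrt n/k)^k$, where $k=\lfloor\frac12\log_2n\rfloor$. If $E$ were
lacunary, this dimension would be $n^{O(\log\log n)}$. By
Theorem~\ref{thm:dichotomy}, $E$ therefore contains all even integers, and
Lemma~\ref{lem:squares} applies.

The $\Z_2$-module $H^{2j}/(c_1,\dots,c_{j-1})$ is generated by $c_j^2$ and
$c_{2j}$. Mod $2$ it is generated by $c_{2j}$ alone, so $c_j^2=\lambda c_{2j}$
in this module. Since $2j\in E$, we have $\lambda=0$. Thus
\begin{equation}\label{eq:rewrite}
c_j^2\in(c_1,\dots,c_{j-1})\subset H\qquad(j\ge1).
\end{equation}

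We deduce that $c_j^{j^2+1}=0$. Rewriting a square by \eqref{eq:rewrite}
increases the exponent vector of a monomial lexicographically. So repeated
rewriting expresses every monomial in terms of squarefree ones. Give $c_i$ the
value $\max(j+1-i,0)$, and a monomial the sum of the values of its factors.
Rewriting never lowers the value, because it replaces $c_i^2$ by products of
at least two factors of total weight $2i$. Now $c_j^e$ has value $e$, whereas
a squarefree monomial has value at most $j(j+1)/2\le j^2$.

The module $(Y/\fo)U$ is cyclic and concentrated in even weights. It is
therefore a quotient of $\cP/(P^1)$, whose Poincar\'e series is $h(t^2)$. The
same bound then holds for the quotient of $H\otimes\Q$ by its elements of odd
weight. These elements generate the ideal $(c_j:j\in E_{\mathrm{odd}})$.
Hence, for $0<t<1$,
\[
h(t)\le h(t^2)\prod_{j\in E_{\mathrm{odd}}}(1+t^j+t^{2j}+\dots+t^{j^3}).
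\]
On the other hand,
\[
\frac{h(t)}{h(t^2)}=\prod_{i\ge1}(1+t^{2^i-1})\ge\prod_{i\ge1}(1+t^{2^i})=\frac1{1-t^2}.
\]
Take $t=e^{-1/y}$, with $y$ as in Lemma~\ref{lem:lacunary} for
$E_{\mathrm{odd}}$. We obtain
\[
\frac y2\ \le\prod_{j\in E_{\mathrm{odd}},\,j\le y^2}(j^2+1)\
\prod_{j>y^2}(1-e^{-j/y})^{-1}\ \le\ (2+o(1))\,y^{3/4},
\]
which is false for large $y$.
\end{proof}

\section{Steinberg summands and Thom modules}

In this section we determine the associated graded algebra of a free quotient
in which all the $w_j$ are indecomposable. The argument is purely algebraic.
In \S\ref{sec:steinberg} we describe the answer, and in \S\ref{sec:rigid} we
show that no other is possible.

\subsection{The Steinberg algebra}\label{sec:steinberg}

Sending $w_{j_1}\cdots w_{j_k}$ to $x_1^{j_1-1}\cdots x_k^{j_k-1}$ identifies
the $\cP$-module $\fm^k/\fm^{k+1}$ with the $\Sigma_k$-coinvariants of
$\F_2[x_1,\dots,x_k]$, shifted in weight by $k$. For $k=2$ we call the
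variables $x$ and $y$, and write $\tau$ for their interchange. Let
$\sigma\in GL_2(\F_2)$ have order $3$. Then $N=1+\sigma+\sigma^2$ is a central
idempotent, and it gives a splitting of $\cP$-modules
\[
\fm^2/\fm^3=D\oplus L,\qquad D=\operatorname{im}N,\quad L=\ker N.
\]

\begin{Definition}
The \emph{Steinberg algebra} $\cS=\bigoplus_k\cS_k$ is the quotient of
$\bigoplus_k\fm^k/\fm^{k+1}$ by the ideal generated by $D$.
\end{Definition}

Let $G=GL_k(\F_2)$. Let $\fr\subset\F_2[G]$ be the right ideal generated by
the $1+w$ for $w\in\Sigma_k$ and by $N$, acting on the first two coordinates.
Then
\begin{equation}\label{eq:coker}
\cS_k=\F_2[x_1,\dots,x_k]/\fr\,\F_2[x_1,\dots,x_k].
\end{equation}
The module $\F_2[G]/\fr$ is generated by symbols $[v_1,\dots,v_k]$, indexed by
unordered bases of $\F_2^k$, subject to
\begin{equation}\label{eq:symbols}
[v_1,v_2,v_3,\dots]+[v_2,v_1+v_2,v_3,\dots]+[v_1+v_2,v_1,v_3,\dots]=0.
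\end{equation}
This is a standard presentation of the Steinberg module (compare \cite{LS}).
We include the short argument in the following proof.

\begin{Lemma}\label{lem:basis}
The module $\F_2[G]/\fr$ has dimension $2^{k(k-1)/2}$. The $f_I$, for
admissible $I$ of length $k$, form a basis of $\cS_k$. In particular $\cS$ has
Poincar\'e series $h$.
\end{Lemma}

\begin{proof}
Fix $v\ne0$. By \eqref{eq:symbols} and induction on the number of nonzero
coordinates of $v$ in a basis, every symbol is a sum of symbols containing $v$.
The remaining vectors span one of the $2^{k-1}$ complements of $v$. Induction
on $k$ now bounds the dimension by $2^{k(k-1)/2}$.

Let $\overline B$ and $\overline\Sigma$ be the sums of the elements of the
upper triangular group $B$ and of $\Sigma_k$. The Steinberg idempotent
$e=\overline B\,\overline\Sigma$ generates a right ideal of dimension
$2^{k(k-1)/2}$; see \cite{MP}. We have $e(1+w)=0$. Also $eN=0$, because
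$\overline\Sigma N$ is a sum of cosets $wGL_2(\F_2)$, and $B$ meets
$wGL_2(\F_2)w^{-1}$ in a group of order $2$. Thus $\fr=(1+e)\F_2[G]$, and the
dimension is as stated.

Let $\hat e=\overline\Sigma\,\overline B$ be the conjugate idempotent. It
follows that $z\mapsto\hat e\,\overline\Sigma z$ is an isomorphism
$\cS_k\to\hat e\,\F_2[x_1,\dots,x_k]$. Mitchell and Priddy \cite{MP} prove
that the target has as a basis the polynomials
\[
s_I=P^I(x_1^{-1}\cdots x_k^{-1}),\qquad I\text{ admissible of length }k.
\]
So it suffices to check that $\overline\Sigma f_I=s_I$.

The module $(R/\fm^2)U$ is the span of the $x^j$ with $j\ge-1$, where $U$
corresponds to $x^{-1}$. The $k$-fold Whitney sum therefore gives a
$\cP$-linear map $RU\to((R/\fm^2)U)^{\otimes k}$ sending $U$ to
$x_1^{-1}\cdots x_k^{-1}$. This map kills $\fm^{k+1}U$ and is
$\overline\Sigma$ on $\fm^k/\fm^{k+1}$. Apply it to $P^IU=f_IU$.
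\end{proof}

We shall need some facts about the case $k=2$.

\begin{Lemma}\label{lem:L}
\mbox{}
\begin{enumerate}
\item The monomials $x^iy^i$ and $xy^2$ lie in $D$. The $f_{(a,b)}$ lie in $L$.
\item The map $1+\tau$ embeds $L$ in $\F_2[x,y]$ as a $\cP$-module.
\item If $m\in L$ is killed by $Q_0$ and $Q_1$, then $m$ is the class of a
square in $\F_2[x,y]$. In particular, $m$ is represented by an element of
$\fo$, and it vanishes if its weight is odd.
\item If $m\in L$ has weight $8$ and is killed by $P^1$ and $P^2$, then $m=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $z=x+y$. We have $(1+N)(x^iy^i)=(1+\tau)(x^iz^i)$ and
$(1+N)(xy^2)=(1+\tau)x^3$. By \eqref{eq:length2}, $f_{(a,b)}$ corresponds to
$(xyz)^{b-1}y^r$, where $r=a-2b+1>0$. Applying $N$ gives
$(xyz)^{b-1}(x^r+y^r+z^r)$. The second factor is symmetric and has no diagonal
monomial, so the product lies in the image of $1+\tau$. This proves (1). On
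coinvariants the kernel of $1+\tau$ is spanned by the $x^iy^i$, so (2)
follows.

On $\F_2[x,y]$ we have $Q_0=x^2\partial_x+y^2\partial_y$ and
$Q_1=x^4\partial_x+y^4\partial_y$. A polynomial killed by both has vanishing
partial derivatives, and so is a square. In (3), it follows that
$m\equiv g^2$ modulo $D$ for some $g$, and then $m=((1+N)g)^2$. A monomial with
even exponents corresponds to a product of two $w_j$ with odd indices.

In (4), $(1+\tau)m=g^2$ for a symmetric cubic $g$ with $P^1g=0$. So $g$ is a
multiple of $xyz$. But $N$ fixes $(xyz)^2$ and kills $(1+\tau)m$, so $g=0$.
\end{proof}

\subsection{Rigidity}\label{sec:rigid}

\begin{Theorem}\label{thm:rigid}
Let $Y=R/J$ be a free quotient with $J\subset\fm^2$. Then the associated graded
algebra of $Y$ for the $\fm$-adic filtration is $\cS$.
\end{Theorem}

We measure the failure of the theorem by a single linear map. Freeness gives a
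decomposition of $\cP$-modules $RU=\cP U\oplus JU$. Define a $\cP$-linear map
\[
\delta\colon RU\longrightarrow L
\]
to be zero on $\cP U$, and to send $\rho U$, for $\rho\in J$, to the
$L$-component of the class of $\rho$ in $\fm^2/\fm^3$. We abbreviate
$\delta(zU)$ to $\delta(z)$. Thus $\delta$ kills the $f_I$ and the ideal
$\fm J$. Linearity gives, for example,
\begin{equation}\label{eq:Qdelta}
Q_n\delta(z)=\delta\bigl(Q_nz+p_{2^{n+1}-1}z\bigr).
\end{equation}
Our aim is to prove that $\delta=0$. Put
\[
\fk=\{z\in\fm:\ \delta(\theta z)=0\text{ for all }\theta\in\cP\}.
\]

\begin{Lemma}\label{lem:ideal}
The subspace $\fk$ is a $\cP$-stable ideal. It contains every $\rho\in J$ with
$\delta(\rho)=0$. If $z^2\in\fk$, then $(\theta z)^2\in\fk$ for all
$\theta\in\cP$.
\end{Lemma}

\begin{proof}
Stability is clear. Let $z\in\fk$ and $z'\in R$, and write
$z'U=\theta U+\rho U$ with $\rho\in J$. Then $\delta(z\rho)=0$, and
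$\delta(z\cdot\theta U)=0$ by \eqref{eq:untwist}. So $\delta(zz')=0$, and the
Cartan formula shows that $zz'\in\fk$. The second claim holds because $J$ is
$\cP$-stable and $\delta(\theta\rho)=\theta\delta(\rho)$ for $\rho\in J$. The
third holds because $(\theta z)^2\in\cP(z^2)$.
\end{proof}

\begin{Lemma}\label{lem:low}
The ideal $\fk$ contains $w_1$, $w_2$ and $w_4^2$.
\end{Lemma}

\begin{proof}
We have $w_1^2\in J$, and $L$ vanishes in weight $2$. So $w_1^2\in\fk$. Since
$\delta(w_1)=0$, it follows that $w_1\in\fk$.

Next we show that $w_2^2=w_2w_3=0$ in $Y$. By Lemma~\ref{lem:w1}, $Y/w_1$ is
one-dimensional in weights $3$, $4$ and $5$. It is spanned there by the
indecomposable classes $w_3$, $w_4$ and $w_5$. So in $Y$ we have
\[
w_2^2=b\,w_1w_3,\qquad w_2w_3=d\,w_1w_4
\]
for some $b,d\in\F_2$. In $Y/w_1$ we get $w_3^2=P^2(w_2^2)=0$, and hence
$P^4P^2U=w_2w_4U$. This is nonzero, so $w_1w_2w_4\ne0$ in $Y$. But
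\[
d\,w_1w_2w_4=w_2^2w_3=b\,w_1w_3^2=0,
\]
so $d=0$. Then $w_3^2=P^1(w_2w_3)=0$ in $Y$. Applying $P^2$ to the first
relation gives $0=b\,w_1w_5$, so $b=0$. By Lemmas~\ref{lem:L}(1) and
\ref{lem:ideal}, $w_2^2$ and $w_2w_3$ lie in $\fk$.

Let $m_{i,j}$ be the monomial symmetric function with exponents $(2^i,2^j)$,
where $i\le j$. These span $\cP w_2$: we have $m_{0,0}=w_2$,
$m_{0,j}=Q_{j-1}w_2$ for $j\geq1$, and $m_{i,j}=m_{i-1,j-1}^2$ for $i\ge1$.
Those with $i\ge1$ lie in $\fk$, and $\delta(w_2)=0$. It remains to consider
$u=m_{0,j}$ with $j\ge1$. The classes $Q_0u$ and $Q_1u$ are zero or are of the
form just treated, as is $p_{2^j+2}$ modulo $w_1$. Since $p_3\equiv w_3$
modulo $w_1$, we have $p_3w_2\in\fk$. Hence
\[
p_3u=Q_{j-1}(p_3w_2)+p_{2^j+2}w_2\in\fk .
\]
By \eqref{eq:Qdelta}, $\delta(u)$ is killed by $Q_0$ and $Q_1$. Its weight is
odd, so it vanishes. Thus $w_2\in\fk$.

Let $\fa\subset\fk$ be the $\cP$-stable ideal generated by $w_1$ and $w_2$. It
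contains $w_3$ and $w_5$, and its image in $\fm/\fm^2$ is spanned by $w_1$ and
the $w_{2^j+1}$. So $w_8$ is indecomposable in $R/(J+\fa)$. The Thom module of
this ring is a quotient of $\cP/(\cP P^1+\cP P^2)$, which is one-dimensional
in weight $8$. Therefore $\rho=w_4^2+a$ lies in $J$ for some $a\in\fa$. Now
$\delta(\rho)=\delta(w_4^2)$, and
\[
P^1(w_4^2U)=w_1w_4^2U,\qquad
P^2(w_4^2U)=\bigl((w_5+w_1w_4)^2+w_2w_4^2\bigr)U
\]
both lie in $\fa U$. By Lemma~\ref{lem:L}(4), $\delta(\rho)=0$. So $\rho$, and
hence $w_4^2$, lies in $\fk$.
\end{proof}

\begin{Lemma}\label{lem:odd}
The ideal $\fk$ contains $\fo$.
\end{Lemma}

\begin{proof}
We already have $p_1,p_3\in\fk$. Since $p_7\equiv w_7\equiv P^3w_4$ modulo
$(w_1,w_2,w_3)$, we also have $p_7^2\in\fk$. By \eqref{eq:digit}, $\fk$
contains $p_j$ whenever $\alpha(j)\le2$, and whenever $j$ is even and
$\alpha(j)=3$.

Put $d_j=\delta(p_j)$. For odd $j$ we have $Q_np_j=p_{j+2^{n+1}-1}$, so
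\eqref{eq:Qdelta} gives
\begin{equation}\label{eq:Q01}
Q_0d_j=d_{j+1},\qquad Q_1d_j=d_{j+3}\qquad(j\text{ odd}).
\end{equation}
If $j$ is odd and $\alpha(j)=3$, then $j+1$ and $j+3$ are even with
$\alpha\le3$. So $d_j=0$ by Lemma~\ref{lem:L}(3). This proves that
$p_7\in\fk$, and hence
\begin{equation}\label{eq:Q2}
Q_2d_j=d_{j+7}\qquad(j\text{ odd}).
\end{equation}

Suppose that $j$ is least with $d_j\ne0$; then $j>7$. It is odd, since
otherwise $d_j=Q_0d_{j-1}=0$. By \eqref{eq:Q01} and \eqref{eq:Q2},
\[
Q_0d_j=Q_1d_{j-2}=0,\qquad Q_1d_j=Q_2d_{j-4}=0,
\]
contradicting Lemma~\ref{lem:L}(3). So all $d_j$ vanish. The span of the $p_j$
is $\cP$-stable, and it therefore lies in $\fk$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Elements of odd weight lie in $\fo$, so $\delta$ vanishes in odd weights. As
$Q_0$ and $Q_1$ have odd weight, they kill every value of $\delta$. By
Lemma~\ref{lem:L}(3), every value of $\delta$ is represented by an element of
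$\fo$.

Let $z\in\fm^2$ represent an element $d$ of $D$. Write $zU=\theta U+\rho U$
with $\rho\in J$. Since $\theta U\in\fm^2U$, the operation $\theta$ is a sum
of admissible monomials of length at least $2$. By Lemma~\ref{lem:L}(1),
\begin{equation}\label{eq:graph}
\text{the class of }\rho\text{ in }\fm^2/\fm^3\text{ is }d+\delta(\rho).
\end{equation}
Thus $z\in J+\fo+\fm^3$. For $k\ge3$, Lemma~\ref{lem:basis} now gives
\[
\fm^k\subset\langle f_I\rangle+\fm J+\fo+\fm^{k+1}.
\]
The map $\delta$ kills the first three terms on the right. By descending
induction on $k$ in each weight, it kills $\fm^3$.

So $\delta$ induces a $\cP$-linear map $\fm^2/\fm^3\to L$, which kills the
image of $\fo$. In particular it kills $P^{i+j}(x^iy^j)=x^{2i}y^{2j}$. But
$P^{i+j}$ is injective on polynomials of degree $i+j$, so it kills $x^iy^j$,
by Lemma~\ref{lem:L}(2). Hence $\delta$ vanishes on $J$.

By \eqref{eq:graph}, $D$ maps to zero in $\gr Y$. This gives a surjection
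$\cS\to\gr Y$, and both sides have Poincar\'e series $h$.
\end{proof}

\section{Mapping spaces and the Fano plane}

In this section we prove Theorem~\ref{thm:main}. Suppose that
$H^*(Mf)\cong H^*(BP)$. Since $H^1(X)=0$, the $2$-completion of $X$ is simply
connected and has the same cohomology \cite[VII.3.2]{BK}. It also has the same
$2$-adic $K$-theory, so we may replace $X$ by its completion. By
Propositions~\ref{prop:bundle} and \ref{prop:indec} and
Theorem~\ref{thm:rigid}, we have a class $\xi$ whose Chern classes generate
$Y=H^*(X)$, and $\gr Y=\cS$. In \S\ref{sec:lannes} and \S\ref{sec:fano} we
show that no such space exists. In \S\ref{sec:finite} we pass to a finite
range of degrees.

\subsection{The cohomology of the mapping space}\label{sec:lannes}

For an elementary abelian $2$-group $V$, with character group $V^\vee$, put
$Z_V=\Map(BV,X)$. We recall what we need about Lannes' functor $T_V$
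\cite{Lannes,Schwartz}. It is left adjoint to $H^*(BV)\otimes(-)$, it is exact,
and it commutes with suspensions and tensor products. The algebra $T_V^0Y$
consists of the functions on the set of unstable algebra maps $Y\to H^*(BV)$.
For a torus of rank $k$,
\begin{equation}\label{eq:torus}
T_VH^*(BT^k)=H^*(\Map(BV,BT^k))=\bigoplus_{(V^\vee)^k}\F_2[x_1,\dots,x_k].
\end{equation}
Finally, if $Y$ and $T_VY$ are of finite type and $T_VY$ vanishes in degree
$1$, then $T_VY\cong H^*(Z_V)$ \cite[Th\'eor\`eme 3.2.4]{Lannes}.

\begin{Lemma}\label{lem:even}
The space $Z_V$ is connected, and $H^*(Z_V)=T_VY$ is even and of finite type.
Its associated graded algebra, for the powers of the augmentation ideal, is
$T_V\cS$. In particular $\cH_V=H^*(Z_V;\Z_2)$ is torsion-free, with
$\cH_V/2=T_VY$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:squares}, every $w_j$ is nilpotent in $Y$. So the only map
$Y\to H^*(BV)$ is the trivial one, and $T_VY$ is connected. Let $I\subset Y$
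be the augmentation ideal. Then $T_VI$ is the augmentation ideal of $T_VY$,
and $T_V(I^k)=(T_VI)^k$. By exactness, the $k$th graded piece of $T_VY$ is
$T_V\cS_k$. This is a quotient of the $2k$-fold suspension of
\eqref{eq:torus}. Hence $T_VY$ is even and of finite type, and Lannes' theorem
applies.
\end{proof}

By the Atiyah--Segal theorem, the pullback of $\xi$ to $BV\times Z_V$ is
uniquely of the form $\sum_{a\in V^\vee}a\otimes\xi_a$, with
$\xi_a\in K^0(Z_V;\Z_2)$. Restricting to a constant map shows that each $\xi_a$
has rank zero. Put
\[
y_a=c_1(\xi_a)\in\cH_V.
\]
A homomorphism $\varphi\colon V'\to V$ induces a ring map $\cH_{V'}\to\cH_V$,
and uniqueness shows that
\begin{equation}\label{eq:natural}
y_{a'}\longmapsto\sum_{a\circ\varphi=a'}y_a .
\end{equation}

Modulo classes of weight at least $2$ on $Z_V$, the pullback of $w_j$ is
$\sum_ac_1(a)^{j-1}\otimes y_a$. The same formula describes the unit of the
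adjunction for $\cS_1=\Sigma^2H^*(BT^1)$. So the $y_a$ reduce to the basis of
$T_V\cS_1$ in weight one given by \eqref{eq:torus}.

The operators in \eqref{eq:coker} are sums of maps induced by automorphisms of
$T^k$. By exactness, the part of $T_V\cS_k$ of weight $k$ therefore has the
following presentation. It is generated by the monomials
$y_{a_1}\cdots y_{a_k}$, subject to the relations \eqref{eq:symbols} for
arbitrary tuples of characters. Each relation involves only tuples spanning a
single subspace of $V^\vee$, so this group is graded by the subspaces of
$V^\vee$. When $V$ has rank $k$, the summand belonging to $V^\vee$ itself is
$\F_2[G]/\fr$. It is nonzero by Lemma~\ref{lem:basis}, and $GL(V)$ permutes its
generators transitively. We have proved the following.

\begin{Lemma}\label{lem:nonzero}
If $a_1,\dots,a_k$ is a basis of $V^\vee$, then $y_{a_1}\cdots y_{a_k}$ is
nonzero in $\cH_V/2$.\qed
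\end{Lemma}

\subsection{The three-term relation}\label{sec:fano}

A \emph{line} in $V^\vee$ is a set $\Lambda=\{a,a',a''\}$ of three nonzero
characters with sum zero. Put
\[
q_\Lambda=y_ay_{a'}+y_{a'}y_{a''}+y_{a''}y_a\in\cH_V.
\]
The presentation above shows that $q_\Lambda$ vanishes mod $2$. Naturality in
$V$ forces it to vanish integrally.

\begin{Proposition}\label{prop:three}
If $V$ has rank $2$ or $3$, then $q_\Lambda=0$ for every line $\Lambda$.
\end{Proposition}

\begin{proof}
First let $V$ have rank $2$, so that there is one line. Consider the elements
of weight $2$ in $\cH_V$ which are fixed by $GL(V)$ and are killed by the three
maps $\cH_V\to\cH_{V/W}$, where $W$ has order $2$. By \eqref{eq:natural},
$q_\Lambda$ is one of them. All the rings involved are torsion-free, so if
there is a nonzero such element, then there is one which is not divisible by
$2$. It therefore suffices to show that there is no nonzero such element $v$
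in $T_VY$.

The groups $T_V\cS_1$ and $T_V\cS_2$ in weight $2$ are graded by subspaces of
$V^\vee$. The map to $T_{V/W}$ is the projection onto the summands whose
subspace is contained in $(V/W)^\vee$. Every proper subspace is contained in
some $(V/W)^\vee$. So $v$ has zero image in $T_V\cS_1$, and it lies in the
summand of $T_V\cS_2$ spanned by $y_ay_{a'}$, $y_{a'}y_{a''}$ and
$y_{a''}y_a$. An element $\sigma\in GL(V)$ of order $3$ permutes these three
classes, and their sum is zero. Hence $v=(1+\sigma+\sigma^2)v=0$.

Now let $V$ have rank $3$, and let $b$ be a nonzero character. Apply
\eqref{eq:natural} to the relation for the rank two subgroup $\ker b$. The
twelve resulting products are indexed by the pairs of points on the four lines
missing $b$. Thus
\[
\sum_{\Lambda\not\ni b}q_\Lambda=0 .
\]
Each point is missed by four lines, and each pair of points by two. So if $A$
is the $7\times7$ matrix of this system, then $AA^{\mathsf T}$ has diagonal
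entries $4$ and all other entries $2$. It is nonsingular, and $\cH_V$ is
torsion-free, so every $q_\Lambda$ vanishes.
\end{proof}

\begin{Proposition}\label{prop:fano}
Let $V$ have rank $3$, and let $a_1,a_2,a_3$ be a basis of $V^\vee$. In
$\Q[y_a:a\in V^\vee\setminus0]$, the product $y_{a_1}y_{a_2}y_{a_3}$ lies in
the ideal generated by the seven quadrics $q_\Lambda$.
\end{Proposition}

\begin{proof}
Put $b_1=a_2+a_3$, $b_2=a_1+a_3$, $b_3=a_1+a_2$ and $g=a_1+a_2+a_3$. The group
$\Sigma_3$ acts by permuting indices. It has seven orbits on the unordered bases
of $V^\vee$, represented by
\begin{gather*}
\{a_1,a_2,a_3\},\quad\{a_1,a_2,b_1\},\quad\{a_1,a_2,g\},\quad\{a_1,b_2,b_3\},\\
\{a_1,b_1,b_2\},\quad\{a_1,b_2,g\},\quad\{b_1,b_2,g\}.
\end{gather*}
Let $t_0,\dots,t_6$ be the averages over these orbits of the corresponding
cubic monomials, taken in the quotient ring. Thus $t_0=y_{a_1}y_{a_2}y_{a_3}$.
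Averaging the relation $y_bq_\Lambda=0$ gives the following equations.
\[
\begin{array}{c|c|l}
\Lambda&b&\text{equation}\\ \hline
\{a_1,a_2,b_3\}&a_3&t_0+2t_1=0\\
&b_1&t_1+t_3+t_4=0\\
&g&t_2+2t_5=0\\ \hline
\{a_1,b_1,g\}&a_2&t_1+t_2+t_5=0\\
&b_2&t_4+t_5+t_6=0\\ \hline
\{b_1,b_2,b_3\}&a_1&t_3+2t_4=0\\
&g&3t_6=0
\end{array}
\]
The second and sixth give $t_1=t_4$. The third and fourth give $t_1=t_5$. The
fifth and seventh give $t_4+t_5=0$. So $2t_1=0$, and the first gives $t_0=0$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:main}]
Let $V$ have rank $3$. By Propositions~\ref{prop:three} and \ref{prop:fano},
the class $y_{a_1}y_{a_2}y_{a_3}\in\cH_V$ is torsion. By Lemma~\ref{lem:even}
it is zero. This contradicts Lemma~\ref{lem:nonzero}.
\end{proof}

\subsection{A finite range of degrees}\label{sec:finite}

The second assertion follows by compactness. Fix a nonprincipal ultrafilter
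$\cU$ on the positive integers. The ultraproduct $\prod_\cU X_n$ of Kan
complexes is formed in each simplicial degree. This construction commutes with
homotopy groups and preserves Kan fibrations and their fibers. Since $\F_2$ is
finite, there is a natural map of cochain complexes, inducing
\begin{equation}\label{eq:ultra}
\textstyle\prod_\cU H^*(X_n)\longrightarrow H^*(\prod_\cU X_n).
\end{equation}
It is compatible with products and Steenrod operations, since these are
represented by maps between simplicial sets which are finite in each degree.

\begin{Lemma}\label{lem:ultra}
Let the $X_n$ be simply connected and $2$-complete. Suppose that, for each $i$,
the dimension of $H^i(X_n)$ is bounded for large $n$. Then \eqref{eq:ultra} is
an isomorphism.
\end{Lemma}

\begin{proof}
We first show by induction on $i$ that, for large $n$, $\pi_iX_n$ is a
$\Z_2$-module with a bounded number of generators. If this holds below $i$,
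then each mod $2$ Betti number of the Postnikov section $\tau_{<i}X_n$ is
bounded. So
\[
(\pi_iX_n)/2\cong H_{i+1}(\tau_{<i}X_n,X_n;\F_2)
\]
has bounded dimension. The claim follows because $\pi_iX_n$ is derived
$2$-complete.

The map \eqref{eq:ultra} is an isomorphism for the constant sequence
$K(\Z_2,1)$. Indeed, the ultrapower of $\Z_2$ is torsion-free with mod $2$
reduction $\F_2$, so both sides are the cohomology of a circle. The comparison
theorem for Serre spectral sequences gives the same conclusion for
$K(\Z_2,i)$. The fibrations
\[
K(\Z_2,i)\to K(\Z/2^{r_n},i)\to K(\Z_2,i+1)
\]
give it for any sequence of cyclic modules. The lemma follows by taking finite
products and applying the Serre spectral sequence along the Postnikov towers.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:main}]
Suppose that for each $n$ there is a map $f_n\colon X_n\to BGL_1\Sph$ such that
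$H^*(Mf_n)\cong H^*(BP)$ in degrees at most $n+1$. Then $X_n$ is connected with
$H^1(X_n)=0$, so $f_n$ lifts to the universal cover $B$ of $BGL_1\Sph$. The
homotopy groups of $B$ are finite $2$-groups. We may therefore replace $X_n$ by
its $2$-completion, and the diagonal $B\to\prod_\cU B$ is an equivalence. We
obtain a map
\[
\textstyle f\colon\prod_\cU X_n\longrightarrow\prod_\cU B\simeq B.
\]
Its Stiefel--Whitney classes are the images under \eqref{eq:ultra} of those of
the $f_n$. By Lemma~\ref{lem:ultra}, $H^*(Mf)$ is the ultraproduct of the
modules $H^*(Mf_n)$, which is $H^*(BP)$. This contradicts the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The cohomology of $T(n)$ agrees with that of $BP$ below degree $2^{n+2}-2$
\cite[\S6.5]{Ravenel}, so Theorem~\ref{thm:main} applies for large $n$. The
cohomology of $BoP$ is $\cP/\cP P^1$ \cite{Pengelley}. If this were the
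cohomology of $Mf$, then the external sum of $f$ with the Hopf bundle on $S^2$
would have Thom spectrum $Mf\wedge C\eta$. Its cohomology would be
$\cP/\cP P^1\otimes H^*(C\eta)\cong\cP$, again contradicting
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
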